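# Kudla's modularity conjecture over totally real fields, and its arithmetic refinement

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the generating series of special cycles in the Chow group of an orthogonal Shimura variety over a totally real field is a Hilbert–Siegel modular form, in every codimension. For fields other than $\mathbb Q$ this was known in general only under the Beilinson–Bloch conjecture. We also prove modularity of the non-holomorphic series obtained by equipping the cycles with the Garcia–Sankaran Green currents, in the arithmetic Chow group of the canonical model. Both results follow from an automatic convergence theorem for formal Fourier series that need not be holomorphic.

## 1. Introduction

Let $F$ be a totally real field with ring of integers $\mathcal O$ and real embeddings $\sigma_1,\dots,\sigma_d$. Let $V$ be a quadratic space over $F$, of signature $(p,2)$ at $\sigma_1$ and positive definite at the other real places. We assume that $V$ is anisotropic, which is automatic if $F\ne\mathbb Q$. Put $\kappa=p/2+1$ and fix $1\le n\le p$.

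For $x\in V^n$ put $T(x)=(\langle x_i,x_j\rangle)$. For $\tau=u+iv$ in the Hilbert–Siegel half-space of genus $n$, put $q^T=e^{2\pi i\operatorname{Tr}(T\tau)}$. Here $\operatorname{Tr}$ is the matrix trace summed over the real places.

Let $M_K$ be the Shimura variety of $\operatorname{GSpin}(V)$ of neat level $K$. To a $K$-invariant Schwartz function $\varphi$ on $V(\mathbb A_f)^n$, Kudla [K1] attaches special cycle classes $Z(T,\varphi)\in \mathrm{CH}^n(M_K)_{\mathbb C}$. He conjectured that their generating series is modular, and proposed a refinement in arithmetic Chow groups [K1, K2].

### Previous results

- Modularity in cohomology is due to Kudla and Millson [KM].
- For $F=\mathbb Q$, modularity in Chow groups is due to Borcherds [Bo], W. Zhang [Zh] and Bruinier–Raum [BR].
- For general $F$, Yuan, Zhang and Zhang [YZZ] proved the case $n=1$. They proved the case $n>1$ assuming that the series converges. Kudla [K3] proved the conjecture assuming the Beilinson–Bloch conjecture; see also Maeda [Ma].
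- Pollack [P1, P2] proved automatic convergence of holomorphic formal modular forms for many tube domain groups with base field $\mathbb Q$. Raum [Ra] proved the unitary Chow-valued conjecture over all CM fields. He remarks that his method can likely be adapted to the Hilbert–Siegel case, but does not carry this out.
- Sankaran [Sa] proved that each formal Fourier–Jacobi coefficient of the arithmetic series on the canonical model is a non-holomorphic Jacobi form. For $n>1$ he left modularity of the whole series open, noting that his decompositions for different indices are not evidently compatible.

### New results

**Theorem A.** *There are finitely many classes $z_i\in\mathrm{CH}^n(M_K)_{\mathbb C}$ and holomorphic Hilbert–Siegel modular forms $f_i$ of genus $n$ and parallel weight $\kappa$ such that*
$$\sum_T Z(T,\varphi)\,q^T=\sum_i f_i(\tau)\,z_i .$$
*The corresponding adelic generating series is left invariant under $\mathrm{Sp}_n(F)$.*

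With [BR], which covers isotropic spaces over $\mathbb Q$, this proves Kudla's conjecture for every totally real field.

Next let $X$ be a geometrically connected component of $M_K$, over its number field of definition. Thus $X(\mathbb C)=\Gamma\backslash\mathbb D^+$ is compact. Let $\widehat{\mathrm{CH}}{}^n_{\mathbb C}(X)$ be the Gillet–Soulé group with complex coefficients, as in [Sa, §2]. Write $[\eta]$ for the class of $(0,\eta)$. Let $\widehat Z(T,v,\varphi)$ be the special cycle class with its Garcia–Sankaran Green current, recalled in §6.

Let $S$ be a finite-dimensional space of $\Gamma$-invariant Schwartz functions, stable under the Weil representation of the metaplectic cover of $\mathrm{Sp}_n(\mathcal O)$. For a modular form $f$, write $f_T$ for the $T$-th term of its Fourier expansion.

**Theorem B.** *The series $\sum_T\widehat Z(T,v,\cdot)\,q^T$ is a non-holomorphic Hilbert–Siegel modular form of weight $\kappa$ and type $S^\vee$. Precisely, there are*

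- *finitely many classes $z_i\in\widehat{\mathrm{CH}}{}^n_{\mathbb C}(X)$,*
- *smooth modular forms $f_i$ of this weight and type, and*
- *a smooth modular form $\Psi$ of this weight and type, valued in smooth $(n-1,n-1)$-forms on $X(\mathbb C)$,*

*such that for all $T\in\operatorname{Sym}_n(F)$, all $\tau$ and all $\varphi\in S$,*
$$\widehat Z(T,v,\varphi)\,q^T=\sum_i f_{i,T}(\tau)(\varphi)\,z_i+[\Psi_T(\tau)(\varphi)].$$

This is the arithmetic conjecture in the form stated in [Sa, §1], including all singular and indefinite $T$. It concerns the canonical model. We do not treat integral models.

### Method

The starting point is Narita's generalized Eichler–Zagier correspondence [Na, §5]. He regards a Fourier–Jacobi coefficient as a vector in the $L^2$-space of the Jacobi group. The Stone–von Neumann theorem then turns it into a vector-valued automorphic function on metaplectic $\mathrm{SL}_2$, with no use of holomorphy.

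We use the pointwise norm of this function, which is an $L^2$-norm over the Heisenberg quotient. It is a function on one fixed space, $\mathrm{SL}_2(F)\backslash \mathrm{SL}_2(\mathbb A)$, whatever the index. This yields estimates that are uniform in the index and tolerate non-holomorphic terms.

The strategy of combining a quantitative Sturm bound with reduction theory and induction on the discriminant is Pollack's [P1, P2].

## 2. The convergence theorem

Let $\mathbb A$ be the adeles of $F$ and $\psi$ the standard character of $\mathbb A/F$. Let $G=\mathrm{Sp}_n$, of matrix size $2n$, and let $\widetilde G$ be the metaplectic double cover of $G(\mathbb A)$. It contains $G(F)$. Put
$$m(a)=\begin{pmatrix}a&0\\0&{}^ta^{-1}\end{pmatrix},\qquad n(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad T[a]={}^taTa,\qquad K_f=G(\widehat{\mathcal O}).$$
We embed $\mathrm{SL}_2$ in $G$ using the first coordinate. The *corner* of $T$ is its lower right block of size $n-1$. We write $T\ge0$ for "totally positive semidefinite", and $\operatorname{Nm}$ for the product over the real places.

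A *formal series* of weight $\kappa\in\frac12\mathbb Z$ is a family $f=(f_T)_{T\in\operatorname{Sym}_n(F)}$ of continuous functions on $\widetilde G$. We require that they have parallel weight $\kappa$ at infinity, are right invariant under one common open subgroup of $\widetilde G_f$, and satisfy
$$f_T(n(b)m(\gamma)g)=\psi(\operatorname{tr}Tb)\,f_{T[\gamma]}(g)\qquad(b\in\operatorname{Sym}_n(\mathbb A),\ \gamma\in\mathrm{GL}_n(F)).\tag{1}$$
Then $|f_T|$ is a function on $G(\mathbb A)$. Define classical coefficients by
$$f_T\big(g_f\,n(u)m(v^{1/2})\big)=\operatorname{Nm}(\det v)^{\kappa/2}\,c(T,v;g_f)\,q^T .$$
For fixed $g_f$ they vanish unless $T$ lies in a certain lattice.

Let $|T|$ be the largest absolute value of an eigenvalue of any $\sigma_j(T)$. Let $\lambda(v)$ be the minimum of $1$ and all eigenvalues of $v$. Put
$$Y=Y(T,v)=(1+|T|)(\operatorname{Tr}v+\operatorname{Tr}v^{-1}).$$

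We call $f$ *holomorphic* if $c(T,v;g_f)$ is independent of $v$ and vanishes unless $T\ge0$. No growth condition is imposed.

We call $f$ *tame* if for each $g_f$ there are $C,B,\varepsilon>0$ such that, for all $T$ and $v$,
$$|c(T,v;g_f)|\,e^{-2\pi\operatorname{Tr}(Tv)}\le C\,Y^Be^{-\varepsilon\lambda(v)|T|}.\tag{2}$$
The constants can then be taken uniform for $g_f$ in a compact set. The sum of (2) over $T$ is bounded by a power of $\operatorname{Tr}v+\operatorname{Tr}v^{-1}$.

**Theorem C.** *Let $f=f^++f^-$, where $f^+$ is a holomorphic formal series and $f^-$ is a tame formal series, both of weight $\kappa$. Assume:*

- **(A)** *$f^-_T=0$ whenever some $\xi\in F^n$ has $T[\xi]=0$ and $T\xi\ne0$.*
- **(J)** *For every $M\in\operatorname{Sym}_{n-1}(F)$, the sum $\phi_M$ of the $f_T$ with corner $M$ converges absolutely and locally uniformly, and is left invariant under $\mathrm{SL}_2(F)$.*

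*Then $f^+$ is tame. The series $\sum_Tf_T$ converges to a smooth function of moderate growth on $G(F)\backslash\widetilde G$.*

For $n=1$ the corner is empty and $\phi_M$ is the whole series.

In §§2–4, the letters $C,B,c$ denote positive constants that depend only on $f^\pm$ and may change from line to line.

### Coefficients as invariants of lattices

For $a\in\mathrm{GL}_n(\mathbb A)$ put
$$\|f_T\|(a)^2=\int_{K_f}|f_T(m(a)k)|^2\,dk,\qquad L_a=F^n\cap a_f\widehat{\mathcal O}^n .$$

A *quadratic lattice* is a pair $(T,L)$, where $T\ge0$ and $L\subset F^n$ is an $\mathcal O$-lattice, not necessarily free. We often omit $T$. Every $L$ has the form $L_a$. Define $A(T,L)\ge0$ by
$$\|f_T^+\|(a)=A(T,L_a)\,|\det a|^\kappa\,e^{-2\pi\operatorname{Tr}T[a_\infty]}.\tag{3}$$
By (1) and the product formula, $A$ depends only on the isometry class.

The *discriminant* is
$$\Delta(T,L_a)=\operatorname{Nm}(\det T)\,|\det a_f|^{-2}.$$
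Let $\Delta^*(L)$ be the discriminant of $L$ modulo its radical, with value $1$ in rank zero. The discriminant does not decrease on passing to a sublattice of finite index.

By (1) and right invariance, there is an integer $N_0\geq1$ such that $A(T,L)=0$ unless the bilinear form $N_0T$ is $\mathcal O$-valued on $L$. Call such lattices *$N_0$-integral*. The positive definite ones of rank at most $n$ have $\Delta\ge N_0^{-nd}$.

### Two lemmas from reduction theory

Let $\min(a)$ be the least Euclidean length of $a_\infty^{-1}x$ for $0\ne x\in L_a$.

**Lemma 1.** *For all $a\in\mathrm{GL}_n(\mathbb A)$,*
$$\sum_T\|f_T^-\|(a)^2\le C\big(1+\min(a)^{-1}+|\det a|^{-1}\big)^B .$$

*Proof.* Both sides are left $\mathrm{GL}_n(F)$-invariant. By reduction theory we may take $a=\operatorname{diag}(t_1,\dots,t_n)\,w$. Here $w$ lies in a fixed compact set, and the $t_i>0$ are real numbers embedded diagonally at the infinite places.

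Then $\max t_i\le C\min(a)^{-1}$ and $\prod t_i^d\asymp|\det a|$. So every $t_i^{\pm1}$ is bounded by an expression of the asserted form. Since $a_f$ lies in a compact set, summing the square of (2) proves the lemma. ∎

For $s=n(x)m(\alpha)k\in\mathrm{SL}_2(\mathbb A)$, in Iwasawa coordinates, put $\operatorname{ht}(s)=|\alpha|^{2/d}$. By reduction theory there is $t_0\in(0,1]$, depending only on $F$, such that every $\mathrm{SL}_2(F)$-orbit contains a point of height at least $t_0$. Let $\mathbb A^1$ be the ideles of norm one. Compact quotients are given volume one.

**Lemma 2.** *Let $\Phi\ge0$ be continuous on $\mathrm{SL}_2(F)\backslash\mathrm{SL}_2(\mathbb A)$ and right invariant under the standard maximal compact subgroup. For $r>0$ put*
$$\Pi(r)=\int_{\mathbb A^1/F^\times}\int_{\mathbb A/F}\Phi\big(n(x)m(\alpha\sqrt r)\big)\,dx\,d\alpha .$$
*For $0<t\le\frac12$ we have, with $C$ depending only on $F$,*
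$$\int_t^{2t}\Pi(r)\,\frac{dr}{r^{d+1}}\le Ct^{-2d}\int_{t_0}^{1/t}\Pi(r)\,\frac{dr}{r^{d+1}} .$$

*Proof.* Let $P_1\subset\mathrm{SL}_2$ be the upper triangular subgroup. For an interval $I$, let $N_I(s)$ count the $\gamma\in P_1(F)\backslash\mathrm{SL}_2(F)$ with $\operatorname{ht}(\gamma s)\in I$. By unfolding, $\int\Phi N_I$ is a fixed multiple of $\int_I\Pi(r)r^{-d-1}dr$. So it suffices to prove
$$N_{[t,2t]}(s)\le Ct^{-2d}N_{[t_0,1/t]}(s).$$
We may assume that $\operatorname{ht}(s)=r\in[t,2t]$, and that $s=n(x)m(\alpha\sqrt r)k$ with $x$ and $\alpha$ in fixed compact sets.

Let $\xi$ be the bottom row of $\gamma$. Then $\operatorname{ht}(\gamma s)=\|\xi s\|^{-2/d}$ for the standard adelic norm, and $\|\xi s\|\ge ct^{d/2}\|\xi\|$. Hence $\operatorname{ht}(\gamma s)\ge t$ forces $\|\xi\|\le Ct^{-d}$. By Schanuel's count, $\mathbb P^1(F)$ has $O(t^{-2d})$ such points.

It remains to show that $N_{[t_0,1/t]}(s)\ge1$. Choose $\gamma$ with $\operatorname{ht}(\gamma s)\ge t_0$. If $\gamma\in P_1(F)$, this height is $r\le1$. Otherwise Hadamard's inequality and the product formula give $\|\xi s\|\,\|(0,1)s\|\ge1$. Thus $\operatorname{ht}(\gamma s)\le1/r\le1/t$. ∎

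## 3. An Eichler–Zagier estimate uniform in the index

**Proposition 3.** *Under the hypotheses of Theorem C there are constants $C_0,C,B$ with the following property. Let $L$ be a positive definite $N_0$-integral lattice of rank $n$, and $L_0\subset L$ a primitive sublattice of rank $n-1$. Put $\Delta_0=\Delta(L_0)$. Let $A_0$ be the supremum of $A(L')$ over all semidefinite lattices $L'$ of rank $n$ that contain $L_0$ primitively and satisfy $\Delta(L')\le C_0\Delta_0$. Then*
$$A(L)\le C\,(1+\Delta(L)+\Delta_0)^B\,(1+A_0).$$

*Proof.* Write $L_0=(M,L_h)$ with $h\in\mathrm{GL}_{n-1}(\mathbb A)$. Choose $h_\infty$ so that $M[h_\infty]=1$. Then $|\det h|=\Delta_0^{-1/2}$. For columns $\xi,\eta$ of length $n-1$ put
$$u(\xi)=\begin{pmatrix}1&0\\ \xi&1\end{pmatrix},\qquad a(\alpha,\eta)=\begin{pmatrix}\alpha&0\\ \eta&h\end{pmatrix}.$$

**Step 1: passage to $\mathrm{SL}_2$.** Let $H$ be the Heisenberg group of elements $m(u(\xi))n(b)$ with $b_{11}=0$. It is normalized by $\mathrm{SL}_2$, and $\phi_M$ is left $H(F)$-invariant by (1). Define
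$$\Phi(s)=\int_{K_f}\int_{H(F)\backslash H(\mathbb A)}\big|\phi_M\big(w\,s\,m(\operatorname{diag}(1,h))\,k\big)\big|^2\,dw\,dk .$$
This is the squared Eichler–Zagier norm described in §1.

By (J), $\Phi$ is left $\mathrm{SL}_2(F)$-invariant. It is right invariant under the maximal compact subgroup, because $\mathrm{SL}_2$ commutes with $m(\operatorname{diag}(1,h))$. So Lemma 2 applies.

The group generated by $H$ and the upper unipotent subgroup of $\mathrm{SL}_2$ consists of all $n(b)m(u(\xi))$. Integrating first over $b$ and using Parseval's identity gives
$$\Pi(r)=\int_{\mathbb A^1/F^\times}\int_{(\mathbb A/F)^{n-1}}\ \sum_{T\text{ with corner }M}\|f_T\|\big(u(\xi)\operatorname{diag}(\alpha\sqrt r,h)\big)^2\,d\xi\,d\alpha .\tag{4}$$
Define $\Pi^\pm$ by the same formula with $f^\pm$ in place of $f$. Then
$$\Pi\le2\Pi^++2\Pi^-,\qquad \Pi^+\le2\Pi+2\Pi^-.\tag{5}$$

**Step 2: the non-holomorphic part.** Let $a$ be the matrix appearing in (4), and let $0\ne x=(x_1,x')\in L_a$.

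If $x_1\ne0$, then $\alpha_f^{-1}x_1\in\widehat{\mathcal O}$. By the product formula, the first coordinate of $a_\infty^{-1}x$ has length at least $r^{-1/2}$. If $x_1=0$, then $x'\in L_0$ and $|a_\infty^{-1}x|^2=\operatorname{Tr}M[x']\ge1/N_0$.

Also $|\det a|=r^{d/2}\Delta_0^{-1/2}$. Lemma 1 therefore gives
$$\Pi^-(r)\le C(r+r^{-1}+\Delta_0)^B.\tag{6}$$
Since $\Phi$ is continuous, $\Pi(r)$ is finite. By (5), so is $\Pi^+(r)$.

**Step 3: the holomorphic part.** For $D\in F$ with $D\ge0$, let $L(D,\alpha,\eta)$ be the quadratic lattice $(\operatorname{diag}(D,M),L_{a(\alpha,\eta)})$. It contains $L_0$ primitively. For $\alpha\in\mathbb A^1$,
$$\Delta(L(D,\alpha,\eta))=\operatorname{Nm}(D\alpha_\infty^2)\,\Delta_0.\tag{7}$$

Every $T$ with corner $M$ is uniquely $\operatorname{diag}(D,M)[u(\xi_0)]$ with $D\in F$ and $\xi_0\in F^{n-1}$. By (1), the sum over $\xi_0$ unfolds the $\xi$-integral in (4) to $\mathbb A^{n-1}$.

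Substitute $\eta=\alpha\sqrt r\,\xi$ and use (3). The integral over $\eta_\infty$ is Gaussian and contributes a constant times $|\det h_\infty|$. Each coset of $h_f\widehat{\mathcal O}^{n-1}$ contributes a constant times $|\det h_f|$. We obtain
$$\Pi^+(r)=c\,\Delta_0^{-\kappa-1/2}\,r^{d(\kappa-(n-1)/2)}\,Q(r),\tag{8}$$
where
$$Q(r)=\int_{\mathbb A^1/F^\times}\ \sum_{D\ge0}\ \sum_{\eta\in\mathbb A_f^{n-1}/h_f\widehat{\mathcal O}^{n-1}}A(L(D,\alpha,\eta))^2\,e^{-4\pi r\operatorname{Tr}(D\alpha_\infty^2)}\,d\alpha .$$

The function $Q$ is finite and non-increasing. Insert (5), (6) and (8) into Lemma 2. Use $Q(r)\ge Q(2t)$ on the left and $Q(r)\le Q(t_0)$ on the right. After renaming $2t$ as $t$, we get
$$Q(t)\le Ct^{-B}\big(Q(t_0)+E\big)\quad(0<t\le1),\qquad E=(1+\Delta_0)^B.\tag{9}$$
The constants are independent of $L_0$.

**Step 4: absorbing the tail.** By (9), $Q(t_0/2)\le C_1(Q(t_0)+E)$. Choose $R$ with $C_1e^{-2\pi t_0R}\le\frac12$. This $R$ is also independent of $L_0$.

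Let $Q_{\le R}$ be the part of $Q(t_0)$ with $\operatorname{Tr}(D\alpha_\infty^2)\le R$. The remaining part is at most
$$e^{-2\pi t_0R}\,Q(t_0/2)\le\tfrac12\big(Q(t_0)+E\big).$$
As $Q(t_0)$ is finite, it follows that
$$Q(t_0)\le2Q_{\le R}+E.\tag{10}$$

We now count the nonzero terms of $Q_{\le R}$, with $\alpha$ in a fixed compact set of representatives. Integrality requires
$$N_0\,{}^th_fM\eta\in\widehat{\mathcal O}^{n-1},\qquad N_0(D\alpha_f^2+M[\eta])\in\widehat{\mathcal O}.$$
The first condition leaves $N_0^{d(n-1)}\Delta_0$ classes $\eta$. For each of these, the second confines $D$ to a coset of one of finitely many fractional ideals. Since $D$ lies in a bounded region, it has $O(1)$ possible values.

By (7), all these lattices have discriminant at most $C_0\Delta_0$, where $C_0=(R/d)^d$. So $Q_{\le R}\le C\Delta_0A_0^2$. Now (9) and (10) give
$$Q(t)\le Ct^{-B}(1+\Delta_0)^B(1+A_0)^2\qquad(0<t\le1).\tag{11}$$

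**Step 5: extracting one coefficient.** Choose the first basis vector orthogonal to $L_0$. By the Iwasawa decomposition, $L\cong L(D,\alpha,\eta)$ for some $D,\alpha_f,\eta$.

Put $\delta=\Delta(L)/\Delta_0$. Choose $\alpha_\infty$ so that $D\alpha_\infty^2=\delta^{1/d}$ at every real place. Then $\alpha\in\mathbb A^1$.

Consider the $\beta\in\mathbb A^1$ with $\beta_f\in\widehat{\mathcal O}^\times$ and $\beta_\sigma^2<2$ at every real place. Their image in $\mathbb A^1/F^\times$ has fixed positive measure. At each $\alpha\beta$, the lattice $L$ occurs in the integrand of $Q$. Hence
$$Q(t)\ge c\,A(L)^2e^{-8\pi d\,t\,\delta^{1/d}}.$$
Take $t=(1+\delta)^{-1}$ and apply (11). Since $\delta\le C\Delta(L)$, the proposition follows. ∎

## 4. Proof of Theorem C

We prove by induction on $n$ that
$$A(L)\le C(1+\Delta^*(L))^B\qquad\text{for all quadratic lattices }L.\tag{12}$$
Only $N_0$-integral lattices matter.

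**Degenerate lattices.** If $n=1$, there are finitely many isometry classes, one for each ideal class.

Let $n>1$. The intersection of $L$ with a line in its radical is a direct summand. Hence
$$L\cong\big(\operatorname{diag}(T',0),\,L_{\operatorname{diag}(a',\beta)}\big),$$
where $\beta$ lies in a fixed finite set of finite ideles representing the class group.

Embed the metaplectic group of genus $n-1$ using the first $n-1$ coordinates. For $g_0\in\widetilde G_f$ put
$$f'^{\,\pm}_{T'}(g')=f^\pm_{\operatorname{diag}(T',0)}(g'g_0).$$
These are formal series of genus $n-1$, respectively holomorphic and tame, and (A) is inherited.

If $T_{nn}=0$ and $f_T\ne0$, the last row of $T$ vanishes, by (A) and semidefiniteness. Therefore the Fourier–Jacobi coefficient of $f'$ of index $M'$ is $\phi_{\operatorname{diag}(M',0)}(g'g_0)$. So (J) is inherited too.

Apply the induction hypothesis with $g_0=m(\operatorname{diag}(1,\beta))k$, for $k\in K_f$. Only finitely many series arise. By invariance under an open subgroup, $|f'^+_{T'}(m(a'))|\le C\|f'^+_{T'}\|(a')$. Averaging over $k$ gives (12) for degenerate $L$.

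**Choosing a small sublattice.** Let $(T,L)$ be positive definite of discriminant $\Delta$. Its dual $\{\xi:{}^t\xi TL\subset\mathcal O\}$ has discriminant $\Delta^{-1}$. By Minkowski's theorem, the dual contains $\xi\ne0$ with $\operatorname{Tr}T[\xi]\le C\Delta^{-1/(nd)}$. Thus $\operatorname{Nm}T[\xi]\le C\Delta^{-1/n}$.

Put $L_0=L\cap\xi^\perp$. The orthogonal projection of $L$ to $F\xi$ is $\mathfrak b\,\xi/T[\xi]$ for a nonzero integral ideal $\mathfrak b$. Its discriminant is
$$\operatorname{Nm}(\mathfrak b)^2/\operatorname{Nm}T[\xi]\ge c\Delta^{1/n}.$$
The product of this discriminant with $\Delta(L_0)$ is $\Delta$. Therefore
$$\Delta(L_0)\le C\Delta^{1-1/n}.\tag{13}$$

**The recursion.** Put
$$\mathcal A(x)=1+\sup\{A(L):L\text{ positive definite},\ \Delta(L)\le x\}.$$
This is finite, because only finitely many isometry classes contribute. Indeed, the trace form of $N_0T$ makes $L$ a positive definite integral $\mathbb Z$-lattice of bounded determinant, and there are finitely many of these. On each, a $\mathbb Z$-basis of $\mathcal O$ acts by integral operators of bounded norm. The trace form and the $\mathcal O$-action determine $T$.

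Apply Proposition 3 with the sublattice in (13). If a lattice $L'$ in the definition of $A_0$ is degenerate, then $L_0$ has finite index in $L'$ modulo its radical. So $\Delta^*(L')\le\Delta(L_0)$, and $A(L')$ has already been bounded. The other $L'$ have discriminant at most $C_0\Delta(L_0)$. Hence
$$\mathcal A(x)\le Cx^B\mathcal A(Cx^{1-1/n})\qquad(x\ge1).$$

For $x$ beyond some $x_0\ge2$, this gives $\mathcal A(x)\le x^{B+1}\mathcal A(x^{1-1/(2n)})$. Iterating,
$$\mathcal A(x)\le \mathcal A(x_0)\,x^{2n(B+1)}\qquad(x\ge1).$$
This proves (12).

**Convergence.** Fix $g_f$, with image $n(b)m(a)k$ in $G(\mathbb A_f)$. Then $|c^+(T;g_f)|\le C_{g_f}A(T,L_a)$.

The lattice $L_a$ contains fixed multiples of the standard basis vectors. A subset of these spans a sublattice of finite index modulo the radical. So $\Delta^*(T,L_a)\le C_{g_f}(1+|T|)^{nd}$, and $c^+(T;g_f)$ grows polynomially. Since $\operatorname{Tr}(Tv)\ge\lambda(v)|T|$ for $T\ge0$, the series $f^+$ is tame.

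Thus $\mathbf f=\sum f_T$ converges absolutely and locally uniformly. By (1) and (J), it is left invariant under the rational Siegel parabolic and under $\mathrm{SL}_2(F)$. These generate $G(F)$. Summing (2) on a Siegel set gives moderate growth.

**Smoothness.** By (2), $\mathbf f$ has continuous left derivatives of all orders along the Lie algebra of the archimedean Siegel unipotent radical. By automorphy, the same holds along its $G(F)$-conjugates.

These conjugates span the archimedean Lie algebra of $G$. Choose a basis $D_1,\dots,D_m$ among them. For every $k$, the elliptic operator $\sum D_i^{2k}$ sends $\mathbf f$ to a continuous function. By elliptic regularity, $\mathbf f$ is smooth. ∎

## 5. Proof of Theorem A

Let $\omega$ be the Weil representation. We use the following standard construction, here and in §6. Suppose that $c(T,v,\varphi)$ is continuous in $v$ and linear in $\varphi$, and depends only on the restriction of $\varphi$ to $\{x:T(x)=T\}$. Suppose also that
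$$c\big(T,\gamma v\,{}^t\gamma,\varphi(\,\cdot\,\gamma)\big)=c(T[\gamma],v,\varphi)\qquad(\gamma\in\mathrm{GL}_n(F)).\tag{14}$$
Then the coefficients $c(T,v,\omega(g_f)\varphi)$ define a formal series of weight $\kappa=p/2+1$. This follows from the formulas for $\omega$ on the Siegel parabolic.

We recall the cycles from [YZZ]. A tuple $x\in V(\mathbb A_f)^n$ is *admissible* if the form on its $F$-span is $F$-valued and totally positive. Such a tuple is a $\operatorname{GSpin}(V)(\mathbb A_f)$-translate of a rational tuple [YZZ, Lemma 2.1].

If the span has dimension $r$, then $Z(x)_K$ is the associated Shimura subvariety class times $c_1(\mathcal L^\vee)^{n-r}$, where $\mathcal L$ is the tautological bundle. One sets
$$Z(T,\varphi)=\sum\varphi(x)Z(x)_K,$$
summed over the $K$-orbits of admissible $x$ with $T(x)=T$. The sum is finite.

We use the following result [YZZ, Theorem 1.3]: *for $n=1$, every linear functional applied to the adelic generating series gives an absolutely convergent series that is left invariant under $\mathrm{SL}_2(F)$.*

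Let $\ell$ be any linear functional on $\mathrm{CH}^n(M_K)_{\mathbb C}$. Since $Z(x\gamma)_K=Z(x)_K$, the numbers $\ell(Z(T,\varphi))$ define a holomorphic formal series $f^\ell$. We verify (J) by the argument of [Zh, YZZ].

Write $x=(x_1,y)$ with $T(y)=M$. For fixed $g_f$, finitely many $K$-orbits of $y$ contribute. We treat them separately. After a Hecke translation we may assume that $y$ is rational.

Let $U$ be the span of $y$, let $V'=U^\perp$, and let $K'$ be the stabilizer of $y$ in $K$. Let $\iota$ be the map from the Shimura variety of $V'$ to $M_K$. The tuple $(x_1,y)$ is admissible exactly when $x_1=\xi+x'$, with $\xi\in U$ and $x'\in V'(\mathbb A_f)$ admissible. In that case
$$Z(x_1,y)_K=c_1(\mathcal L^\vee)^{\,n-1-\dim U}\cdot\iota_*Z(x')_{K'} .$$

Fix $g\in\widetilde G$, and consider the contribution of $y$ to $\phi_M(sg)$ as a function of $s$ in metaplectic $\mathrm{SL}_2(\mathbb A)$. This group acts only on $x_1$, through the tensor product of the Weil representations for $U$ and $V'$. At infinity we use the positive definite spaces of the same dimensions, which give the holomorphic factors $q^T$.

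The function $\omega(g_f)\varphi(\cdot,y)$ is a finite sum of tensors whose second factors are $K'$-invariant. The archimedean factor $e^{2\pi i\operatorname{Tr}(T(x)\tau)}$ is a Schwartz function of $\xi$ times $e^{2\pi i\operatorname{Tr}(\tau_{11}\langle x',x'\rangle)}$. The latter is a multiple of an $\mathrm{SL}_2$-translate of the Gaussian.

So the contribution of $y$ is a finite sum of products of two factors: a theta function for $U$, and a linear functional of the divisor series for $V'$. Both converge absolutely and are left $\mathrm{SL}_2(F)$-invariant. The convergence is locally uniform because $|q^T|$ decreases as $v$ increases. This proves (J).

By Theorem C with $f^-=0$, each $f^\ell$ sums to a holomorphic automorphic form. Its weight and level do not depend on $\ell$. Such forms make up a finite-dimensional space. By duality, the classes $Z(T,\omega(g_f)\varphi)$ span a finite-dimensional space. Take a basis $z_i$ of it, and functionals $\ell_i$ extending the dual basis. The forms $f^{\ell_i}$ give Theorem A. ∎

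## 6. Proof of Theorem B

### 6.1 Green currents and Sankaran's theorem

We recall the construction from [GS, §§2 and 4] and [Sa, §2].

For $y\in V\otimes_{\sigma_1}\mathbb R$ and $z\in\mathbb D^+$, let $y_z$ be the projection of $y$ to the negative plane $z$. Put $R(y)=R(y,z)=-2\langle y_z,y_z\rangle$. For a tuple, let $R$ be the sum over its components.

The majorant $\langle y,y\rangle+R(y,z)$ is positive definite. The function $R(y,\cdot)$ is the squared norm of a holomorphic section of a Hermitian line bundle. For a basis of a positive definite subspace, these sections vanish transversally.

The normalized Kudla–Millson form $\vartheta(y)$ is a closed $(1,1)$-form. It has the shape $e^{-2\pi R(y)}(\Omega+b(y))$, where $\Omega=\vartheta(0)$ and $b(y)$ is smooth in $z$ and quadratic in $y$. It satisfies
$$t\frac{d}{dt}\vartheta(\sqrt t\,y)=-dd^c e^{-2\pi tR(y)}.\tag{15}$$

The form
$$\nu(y_1,\dots,y_n)=\sum_{i}e^{-2\pi R(y_i)}\bigwedge_{j\ne i}\vartheta(y_j)$$
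is invariant under the right action of $\mathrm O(n)$ on tuples.

Choose $a\in\mathrm{GL}_n(\mathbb R)$ with $a\,{}^ta=\sigma_1(v)$, and write $xa$ for $\sigma_1(x)a$. Put
$$\mathfrak g(T,v,\varphi)=\sum_{x\in V^n,\ T(x)=T}\varphi(x)\ \operatorname*{CT}_{\rho=0}\int_1^\infty\nu(\sqrt s\,xa)\,\frac{ds}{s^{1+\rho}},\tag{16}$$
where CT is the constant term of the meromorphic continuation as a current.

The class $\widehat Z(T,v,\varphi)$ is represented by $(Z,\mathfrak g(T,v,\varphi)+\mathfrak g_0)$. The pair $(Z,\mathfrak g_0)$ comes from cutting the special cycle with the $(n-\operatorname{rank}T)$-th power of the metrized cotautological class. It is independent of $v$, and is zero unless $T\ge0$.

The substitution $x\mapsto x\gamma$ shows that these classes satisfy (14). Their curvatures are the Fourier coefficients of the Kudla–Millson theta series $\Theta_{\rm KM}$. This is a smooth modular form of weight $\kappa$, valued in closed $(n,n)$-forms [KM].

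We also need the larger group $\widehat{\mathrm{CH}}{}^n_{\mathbb C}(X,\mathcal D_{\rm cur})$ of Burgos–Kramer–Kühn; see [Sa, §2]. It contains $\widehat{\mathrm{CH}}{}^n_{\mathbb C}(X)$. In it, $[\eta]$ is defined for every $(n-1,n-1)$-current $\eta$ and has curvature $dd^c\eta$.

For a $\Gamma$-stable integral lattice $\Lambda\subset V$, let $S(\Lambda^n)$ be the space of $\Gamma$-invariant functions on $(\Lambda^\vee/\Lambda)^n$. Every $\Gamma$-invariant Schwartz function lies in one of these spaces.

**Theorem** (Sankaran [Sa, Theorem 1.1]). *Fix $\Lambda$ and $M\in\operatorname{Sym}_{n-1}(F)$. The classes $\widehat Z(T,v,\cdot)$, for $T$ with corner $M$, are the Fourier coefficients of a finite sum*
$$\sum_j h_j(\tau)z_j+[\Xi(\tau)].$$
*Here $z_j\in\widehat{\mathrm{CH}}{}^n_{\mathbb C}(X,\mathcal D_{\rm cur})$, and $\Xi$ is current-valued. The $h_j$, and the pairings of $\Xi$ with smooth forms, are smooth functions that transform as Jacobi forms of weight $\kappa$, index $M$ and type $S(\Lambda^n)^\vee$ under the metaplectic Jacobi group over $\mathcal O$. For $n=1$, read Hilbert modular forms.*

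### 6.2 Reduction to scalar series

Fix a Kähler metric on $X(\mathbb C)$, with harmonic projection $\mathsf H$. Hodge theory gives a continuous linear operator $\mathsf G$ from closed smooth $(n,n)$-forms to smooth $(n-1,n-1)$-forms, with
$$dd^c\mathsf G=1-\mathsf H,\qquad \mathsf H\mathsf G=0.$$

Define a projector on $\widehat{\mathrm{CH}}{}^n_{\mathbb C}(X)$ by
$$\operatorname{pr}(z)=z-[\mathsf G\operatorname{curv}(z)].$$
A $dd^c$-closed current equals its harmonic projection modulo $\operatorname{im}\partial+\operatorname{im}\bar\partial$. Hence $\operatorname{pr}[\eta]=[\mathsf H\eta]$ whenever $dd^c\eta$ is smooth.

Let $\ell$ be a linear functional with $\ell=\ell\circ\operatorname{pr}$. By Poincaré duality, there is a unique harmonic form $\zeta=\zeta_\ell$ of type $(p-n+1,p-n+1)$ such that
$$\ell([\eta])=\int_{X(\mathbb C)}\eta\wedge\zeta\tag{17}$$
for all such $\eta$.

If $\eta$ is any current and $[\eta]$ lies in the Gillet–Soulé subgroup, then its curvature $dd^c\eta$ is smooth. So $\ell$ extends to the larger group in such a way that (17) holds for all currents.

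Put $c(T,v,\varphi)=\ell(\widehat Z(T,v,\varphi))$. By Sankaran's theorem, the coefficients with corner $M$ are those of a smooth Jacobi form. In particular they are continuous in $v$, and define a formal series $f^\ell$ as in §5.

The Fourier series of a smooth function converges absolutely and locally uniformly. Applying the transformation law to every $\omega(g_f)\varphi$ shows that the adelic function $\phi_M$ is left invariant under $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. By (1), it is invariant under the upper unipotent subgroup of $\mathrm{SL}_2(F)$. These generate $\mathrm{SL}_2(F)$, so $f^\ell$ satisfies (J).

Since $V$ is anisotropic, for $x\in V^n$ and $\xi\in F^n$ we have
$$T(x)[\xi]=0\ \Longrightarrow\ x\xi=0\ \Longrightarrow\ T(x)\xi=0.\tag{18}$$

Let $T\ge0$ have rank $r$. Choose $v_T$ with $\sigma_1(v_T)=a\,{}^ta$ and $\sigma_1(T)[a]=\operatorname{diag}(1_r,0)$. By (18), each $x$ in (16) kills the radical of $T$. So two choices of $a$ change $xa$ only by an element of $\mathrm O(n)$. We may therefore define
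$$c^+(T,\varphi)=\begin{cases}c(T,v_T,\varphi)&T\ge0,\\0&\text{otherwise,}\end{cases}\qquad c^-=c-c^+ .$$

The matrix $\gamma\,v_{T[\gamma]}\,{}^t\gamma$ is a valid choice of $v_T$. Hence $c^+$ and $c^-$ both satisfy (14). We obtain $f^\ell=f^++f^-$ with $f^+$ holomorphic. Condition (A) follows from (18).

### 6.3 The non-holomorphic part is tame

**Proposition 4.** *For each $\Gamma$-invariant $\varphi$, the coefficients $c^-(T,v,\varphi)$ satisfy (2).*

*Proof.* Constants may now depend on $\varphi$ and $\zeta$. Put
$$I(T,v)=\int_{X(\mathbb C)}\mathfrak g(T,v,\varphi)\wedge\zeta.$$
By (17), $c^-=I(T,v)-I(T,v_T)$ if $T\ge0$, and $c^-=I(T,v)$ otherwise.

We compute integrals over $X(\mathbb C)$ using a compactly supported smooth function on $\mathbb D^+$ whose translates under the deck group sum to one. Thus $z$ ranges over a fixed compact set. The tuples $x$, and hence the matrices $T$, range over fixed lattices.

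Fix a norm on $V^n\otimes_{\mathbb Q}\mathbb R$. For $T(x)=T$, positivity of the majorant gives
$$R(xa,z)+\operatorname{Tr}(Tv)\ge c\,\lambda(v)\|x\|^2,\qquad\text{and also}\qquad |T|\le C\|x\|^2.\tag{19}$$

For a fixed integer $N$, the nonzero eigenvalues of all the $\sigma_j(NT)$ are the nonzero roots of a monic integer polynomial of degree $nd$. Their product therefore has absolute value at least one. By the minimax principle, every nonzero eigenvalue $\mu$ of $\sigma_1(T)[a]$ then satisfies
$$Y^{-B}\le|\mu|\le Y^B.\tag{20}$$

**Case 1: $T$ is not semidefinite.** If the sum (16) is nonempty, then $\sigma_1(T)[a]$ has a negative eigenvalue $\mu$. Let $e$ be a unit eigenvector. The vector $y=xae$ has $\langle y,y\rangle=\mu$. So for all $z$,
$$R(xa,z)\ge R(y,z)\ge|\mu|\ge Y^{-B}.$$

We also have
$$|\nu(\sqrt s\,xa)|\le C(1+s\|xa\|^2)^{n-1}e^{-2\pi sR(xa,z)}.$$
So the integral in (16) converges at $\rho=0$, and is at most $CY^B(1+\|x\|)^{2n}e^{-2\pi R(xa,z)}$. By (19),
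$$|I(T,v)|\,e^{-2\pi\operatorname{Tr}(Tv)}\le CY^B\sum_{T(x)=T}(1+\|x\|)^{2n}e^{-c\lambda(v)\|x\|^2}.$$
Half of the exponent supplies the factor $e^{-\varepsilon\lambda(v)|T|}$. With the other half, the sum over the entire lattice is $O(\lambda(v)^{-B})$. This proves (2).

**Case 2: $T\ge0$ has rank $r$.** Choose $a$ with $a\,{}^ta=\sigma_1(v)$ and
$$\sigma_1(T)[a]=\operatorname{diag}(\mu_1,\dots,\mu_r,0,\dots,0).$$
By (18), $xa=(y_1,\dots,y_r,0,\dots,0)$, where the $y_i$ are orthogonal and of positive norm.

For $t\in\mathbb R_{>0}^r$, let $v(t)$ be obtained from $v$ by replacing its first component by $a\operatorname{diag}(t,1_{n-r})\,{}^ta$. Then $v(1,\dots,1)=v$, and $v(\mu_1^{-1},\dots,\mu_r^{-1})$ is a choice of $v_T$.

Put $e_i=e^{-2\pi t_iR(y_i)}$ and
$$J_i(t)=\int_{X(\mathbb C)}\ \sum_{T(x)=T}\varphi(x)\,e_i\bigwedge_{j\le r,\ j\ne i}\vartheta(\sqrt{t_j}\,y_j)\wedge\Omega^{n-r}\wedge\zeta .$$
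By (19), the sums converge locally uniformly with all derivatives. We establish three facts.

*(a) The form $\theta=\sum_iJ_i(t)\,dt_i/t_i$ is closed.* We have
$$e_i\,dd^ce_j-e_j\,dd^ce_i=d(e_i\,d^ce_j-e_j\,d^ce_i).$$
All the other factors in the integrand are closed. So (15) and Stokes' theorem give $t_j\partial_jJ_i=t_i\partial_iJ_j$.

*(b) For fixed $T$ and $v$, $J_i(st)=O(1/s)$ as $s\to\infty$, locally uniformly in $t$.* By (19), all but finitely many $x$ have $R(xa,z)\ge1$ throughout our compact set. Their total contribution decays exponentially in $s$.

Each remaining term is bounded by $Cs^{r-1}\exp(-cs\sum_jR(y_j))$. The $r$ holomorphic sections involved vanish transversally. The integral of the exponential is therefore $O(s^{-r})$.

*(c) We have $I(T,v(t))=\int_1^\infty\sum_iJ_i(st)\,ds/s$.* As in (b), all but finitely many terms of (16) form an absolutely convergent sum that is entire in $\rho$. So we may sum over $x$ before taking the constant term.

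The first $r$ summands of $\nu$ give the stated integral, which converges by (b). Each of the other $n-r$ summands, paired with $\zeta$, gives
$$\int_{X(\mathbb C)}\sum_x\varphi(x)\bigwedge_{j\le r}\vartheta(\sqrt{st_j}\,y_j)\wedge\Omega^{n-r-1}\wedge\zeta .$$
This is independent of $s$, by (15) and Stokes' theorem. It contributes a multiple of $1/\rho$, whose constant term is zero. This proves (c).

Now integrate $\theta$ around the quadrilateral with vertices $t,st,st',t'$, and let $s\to\infty$. The integral from $st$ to $st'$ tends to zero by (b). By (a) and (c),
$$I(T,v)-I(T,v_T)=\int_{(1,\dots,1)}^{(\mu_1^{-1},\dots,\mu_r^{-1})}\theta .\tag{21}$$

Take the straight path in logarithmic coordinates. By (20), its length is $O(\log Y)$, and $Y^{-B}\le t_i\le Y^B$ along it. We may assume $B\ge1$. Applying (19) with $v=1$, and using $\operatorname{Tr}T\le ndY$, we get
$$\sum_jt_jR(y_j)\ge Y^{-B}R(\sigma_1(x))\ge cY^{-B}\|x\|^2-C .$$
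Summing over the whole lattice gives
$$|J_i(t)|\le CY^B\sum_x(1+\|x\|)^{2n}e^{-cY^{-B}\|x\|^2}\le CY^{B'} .$$

So (21) is bounded by a power of $Y$. Finally, $e^{-2\pi\operatorname{Tr}(Tv)}\le e^{-2\pi\lambda(v)|T|}$ because $T\ge0$. This proves (2). ∎

### 6.4 End of the proof

Theorem C now applies. For every $\ell=\ell\circ\operatorname{pr}$, the series
$$f^\ell(\tau)=\sum_T\ell(\widehat Z(T,v,\cdot))\,q^T$$
is a smooth modular form of weight $\kappa$ and type $S^\vee$.

If $\zeta_\ell=0$, then $c^-=0$. In that case $f^\ell$ lies in the finite-dimensional space of holomorphic forms of this weight and type. Harmonic forms also make up a finite-dimensional space. Hence the linear map $\ell\mapsto f^\ell$ has finite rank.

By duality, the classes $\operatorname{pr}\widehat Z(T,v,\varphi)$, for all $T$, $v$ and $\varphi\in S$, span a finite-dimensional space. Choose a basis $z_i$ of it. Choose functionals $\ell_i=\ell_i\circ\operatorname{pr}$ extending the dual basis. Put
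$$f_i=f^{\ell_i},\qquad \Psi=\mathsf G\,\Theta_{\rm KM}.$$

The operator $\mathsf G$ is continuous and acts only on $X(\mathbb C)$. So $\Psi$ is a smooth modular form, and $\Psi_T=\mathsf G\,\Theta_{{\rm KM},T}$. Applying the identity $z=\operatorname{pr}(z)+[\mathsf G\operatorname{curv}(z)]$ to $z=\widehat Z(T,v,\varphi)\,q^T$ gives Theorem B. ∎
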